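# Harish-Chandra modules and unitary duals of real semisimple quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the category of Harish-Chandra modules of De Commer's quantization of a real semisimple group, in every rank and for every positive $q\neq1$. It is a direct sum of categories of classical Harish-Chandra modules with real infinitesimal character, one for each centralizer in a family indexed by an alcove. The equivalence preserves unitarity in both directions. We deduce the classification of the simple modules, the quantum Mackey bijection proposed by Gaudillot-Estrada, the unitary dual in terms of classical unitary duals, the type I property, and a criterion for property (T).

## 1. Introduction

### 1.1 Setting

Let $G$ be a simply connected complex semisimple group with compact form $U$, and let $\theta$ be an involution of $G$ preserving $U$. Put $K=G^\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $G_{\mathbb R}$ be the real form with Cartan involution $\theta$. We assume it has no compact factors. Fix a real number $h\ne0$, and put $q=e^h$ and $\hbar=h/\pi i$.

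Let $U_q$ be the Drinfeld–Jimbo Hopf $*$-algebra of $U$, let $\mathcal C_q$ be its category of finite-dimensional type 1 modules, and let $\mathcal O_q$ be the algebra of their matrix coefficients. Let $I\subset U_q$ be Letzter's left coideal $*$-subalgebra deforming $U(\mathfrak k)$, with the standard parameters (see §2.3). Let $\mathcal M_q$ be the category of $I$-modules that are direct summands of objects of $\mathcal C_q$. Put
$$B=\{b\in\mathcal O_q:\ b(yz)=\varepsilon(y)b(z)\ \text{ for } y\in I,\ z\in U_q\},\qquad (z\triangleright b)(z')=b(z'z).$$

A **$G_q$-module** is a left $B$-module $E$ which is also a direct sum of objects of $\mathcal M_q$, such that
$$y(be)=(y_{(1)}\triangleright b)(y_{(2)}e)\qquad(y\in I,\ b\in B,\ e\in E).$$
These are De Commer's analogues of $(\mathfrak g,K)$-modules [DC]. They are the nondegenerate modules over a $*$-algebra $\mathcal D$, whose C\*-envelope we denote by $C^*(G_q)$.

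A module is *admissible* if its $I$-multiplicities are finite. It is *unitarizable* if $I$ and $B$ act by $*$-representations for some inner product. Let $\mathcal H_q$ be the category of finitely generated admissible $G_q$-modules.

### 1.2 Previous results

The representation theory was known in two cases.

* For complex $G_{\mathbb R}$, the simple modules are classified by work of Joseph–Letzter, Arano and Voigt–Yuncken (see [VY]). The Mackey analogy is due to Monk–Voigt [MV]. Arano [Ar] reduced the unitary dual to the classical one in type A, reduced a substantial part of it in the other types, and proved property (T) in higher rank.
* For $SL(2,\mathbb R)$, the unitary dual is due to De Commer–Dzokou Talla [DD]. The simple modules and the Mackey analogy are due to Gaudillot-Estrada [GE2, GE3].

In general, De Commer [DC] showed that $C^*(G_q)$ is of type I provided its irreducible representations are admissible. Gaudillot-Estrada [GE1, §4] describes the general representation theory as completely unknown. He classifies the irreducible covariant representations of $(K,G/K)$, that is, the simple $K$-equivariant $\mathbb C[G/K]$-modules, and suggests that they should parametrize the simple $G_q$-modules.

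### 1.3 New results

Let $\mathfrak a_0\subset\mathfrak p\cap\mathfrak g_{\mathbb R}$ be maximal abelian, of dimension $r$, with complexification $\mathfrak a$. Let $\Sigma\supset\Sigma^+$ be the restricted roots, $W$ their Weyl group, and $M$ the centralizer of $\mathfrak a$ in $K$. Put
$$\mathcal A=\{x\in\mathfrak a_0:\ 0\le\alpha(x)\le1\text{ for all }\alpha\in\Sigma^+\},\qquad S=\{e^{2\pi ix}:x\in\mathcal A\}.$$
An element $s\in S$ determines $x\in\mathcal A$, and we always write $a=e^{\pi ix}$.

Let $\mathfrak g_s=\mathfrak k_s\oplus\mathfrak p_s$, $K_s$ and $G_{s,\mathbb R}$ be the centralizers of $s$ in $\mathfrak g$, $K$ and $G_{\mathbb R}$. Then $G_{s,\mathbb R}$ is the group of real points of a connected reductive group. Let $\mathcal H_s$ be the category of finite length $(\mathfrak g_s,K_s)$-modules whose composition factors have real infinitesimal character.

**Theorem A.** *Every simple $G_q$-module is admissible. There are functors $\Phi_s:\mathcal H_s\to\mathcal H_q$ with the following properties.*

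1. *The functor $\Phi=\bigoplus_s\Phi_s:\ \bigoplus_{s\in S}\mathcal H_s\to\mathcal H_q$ is an equivalence of categories.*
2. *The simple objects of $\mathcal M_q$ are labelled by $\tau\in\operatorname{Irr}K$, and $\tau$ occurs in $\Phi_s(X)$ with multiplicity $\dim\operatorname{Hom}_{K_s}(\tau,X)$.*
3. *$\Phi_s(X)$ is unitarizable if and only if $X$ is unitarizable.*

For example, for $Sp(4,\mathbb R)$ the alcove is a triangle. Its vertices contribute $Sp(4,\mathbb R)$ twice and $SL(2,\mathbb R)^2$ once. The other points contribute Levi subgroups.

**Corollary B (quantum Mackey bijection).** *There is an explicit bijection, described in §7.2, from the irreducible covariant representations of $(K,G/K)$ onto the simple $G_q$-modules.*

**Corollary C.** *The algebra $C^*(G_q)$ is liminal, hence of type I. As a set, its spectrum is the disjoint union over $s\in S$ of the irreducible unitary representations of $G_{s,\mathbb R}$ with real infinitesimal character. The trivial representation is isolated if and only if $G_{\mathbb R}$ has property (T).*

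The first step of the proof is of independent interest.

**Theorem D.** *The pair $(\mathcal C_q,\mathcal M_q)$ is unitarily equivalent to $(\operatorname{Rep}G,\operatorname{Rep}K)$, equipped with the Knizhnik–Zamolodchikov (KZ) and cyclotomic KZ associators. The trivial $I$-module corresponds to the trivial $K$-module.*

For standard parameters, this is the module category part of the conjecture of De Commer–Neshveyev–Tuset–Yamashita [DNTY1]. They proved its formal version in [DNTY2] and left the version for real $h$ open. For $\mathcal C_q$ alone the result is known, by Kazhdan–Lusztig and Neshveyev–Tuset.

We do not treat the nonstandard coideals that exist for Hermitian $G_{\mathbb R}$, and we do not determine the spectrum of the reduced C\*-algebra.

The shape of Theorem A is modelled on the reduction of affine Hecke algebras to real central character by Lusztig [Lu] and Barbasch–Moy [BM]. Using monodromy for such a comparison goes back to Cherednik [Ch].

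### 1.4 Notation and classical facts

We use the $\theta$-invariant bilinear form defining $U_q$, and identify $\mathfrak a$ with $\mathfrak a^*$. For a nondegenerate subspace $\mathfrak l\subset\mathfrak g$ with dual bases $e_j,e^j$, put $t^{\mathfrak l}=\sum e_j\otimes e^j$ and $C^{\mathfrak l}=\sum e_je^j$. Subscripts indicate the tensor factors on which an operator acts. Set
$$t=t^{\mathfrak k}+t^{\mathfrak p},\qquad t^\theta=t^{\mathfrak k}-t^{\mathfrak p},\qquad D=\tfrac12(C^{\mathfrak k}-C^{\mathfrak p}),\qquad \Omega_{\sigma V}=2t^{\mathfrak k}_{\sigma V}+D_V$$
for $\sigma\in\operatorname{Rep}K$ and $V\in\operatorname{Rep}G$. These operators commute with $K$. They are Hermitian for inner products invariant under the compact forms.

Let $\mathbb T$ be the image of $\exp\mathfrak a$ in $G/K$. We use the following facts. For the first two see [GE1, §4] and [He].

**(C1)** We have $\mathbb T=\mathfrak a/\pi iQ^\vee$, where $Q^\vee$ is the coroot lattice of $\Sigma$. The closed $K$-orbits in $G/K$ are parametrized by $\mathbb T/W$, and $gK\mapsto g\theta(g)^{-1}$ is a closed embedding into $G$. The alcove $\mathcal A$ is a fundamental domain for $W\ltimes Q^\vee$. Hence the $K$-conjugacy classes of the elements of $S$ are closed and pairwise disjoint, and the stabilizer of $s$ in $W$ is the Weyl group $W_s$ of $\Sigma_s=\{\alpha:\alpha(x)\in\mathbb Z\}$.

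**(C2)** The simple module $V_\lambda$ has a nonzero $K$-fixed vector exactly when $\lambda$ lies in the set $\Lambda^+$ of dominant characters of $\mathbb T$. That vector is unique up to a scalar. The highest weight vector is then $M$-fixed and generates $V_\lambda$ under $K$.

**(C3)** (Harish-Chandra, Kostant–Rallis [KR].) Let $P=U(\mathfrak g_s)\otimes_{U(\mathfrak k_s)}\mathbb C$. Then $\operatorname{End}(P)=P^{K_s}\cong\mathbb C[\mathfrak a]^{W_s}$ is a polynomial ring in $r$ variables, and $\operatorname{Hom}_{K_s}(\tau,P)$ is free over it of rank $\dim\tau^M$.

## 2. Passage to the KZ model

### 2.1 Module functors

The category $\mathcal M_q$ is a left $\mathcal C_q$-module category. A *module functor* is a linear functor $F$ from $\mathcal M_q$ to arbitrary direct sums of objects of $\mathcal M_q$, together with natural isomorphisms
$$c_{V,\sigma}:V\otimes F(\sigma)\to F(V\otimes\sigma)$$
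compatible with units and associators. The following is a standard fact about module categories.

**Lemma 1.** *The assignment $F\mapsto F(\mathbf 1)$ is an equivalence from module functors to $G_q$-modules.*

*Proof.* The algebra $B$ is spanned by the functions $b_{\ell,v}(z)=\ell(zv)$, with $v\in V$ and $\ell\in\operatorname{Hom}_I(V,\mathbf 1)$. Given $F$, put
$$b_{\ell,v}\,e=F(\ell)\,c_{V,\mathbf 1}(v\otimes e).\tag{2.1}$$
Naturality of $c$ makes this well defined, and compatibility with tensor products makes it an action.

Conversely, let $E$ be a $G_q$-module. Let $\mathbf u_V\in\operatorname{End}V\otimes\mathcal O_q$ be the unitary corepresentation matrix of $V$. For $f\in\operatorname{Hom}_I(V,V')$, the matrix $\tilde f=\mathbf u_{V'}^{-1}(f\otimes1)\mathbf u_V$ has entries in $B$, because $\Delta(I)\subset U_q\otimes I$. Put $F(V)=V\otimes E$ and $F(f)=\tilde f$, and extend to direct summands.

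The two constructions are inverse, since every $f$ is a composite of a $U_q$-linear map and a map $1\otimes\ell$. ∎

Note that $\widetilde{f^*}=\tilde f^{\,*}$. This gives the following criterion.

**(H)** Suppose there are $I$-invariant sesquilinear pairings between $F(\sigma)$ and $F'(\sigma)$, preserved by the maps $c$, for which $F(f)$ is adjoint to $F'(f^*)$. Then $b$ on $F(\mathbf 1)$ is adjoint to $b^*$ on $F'(\mathbf 1)$ for all $b\in B$.

### 2.2 The KZ model

Consider an equation $\psi'=A(u)\psi$ on $(0,1)$ with simple poles at $0$ and $1$ and skew-Hermitian residues $R_0,R_1$. It has unique fundamental solutions
$$\psi_0=H_0(u)u^{R_0},\qquad\psi_1=H_1(u)(1-u)^{R_1},$$
with $H_j$ holomorphic at $j$ and $H_j(j)=1$. Its *holonomy* is
$$\operatorname{Hol}(A)=\psi_1^{-1}\psi_0=\lim_{\epsilon\to0}\epsilon^{-R_1}\,(\text{transport from }\epsilon\text{ to }1-\epsilon)\,\epsilon^{R_0}.\tag{2.2}$$
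The factors $\epsilon^{\pm R_j}$ are unitary.

Let $\mathcal C$ be $\operatorname{Rep}G$ with Drinfeld's associator $\operatorname{Hol}\big(\hbar t_{12}/w+\hbar t_{23}/(w-1)\big)$ and braiding $\beta=\mathrm{flip}\circ e^{ht}$. Let $\mathcal M$ be the $\mathcal C$-module category $\operatorname{Rep}K$ with the cyclotomic associator of Enriquez and Etingof,
$$\Psi=\operatorname{Hol}\left(\frac{\hbar\,\Omega_{\sigma V_2}}{w}+\frac{\hbar\, t_{12}}{w-1}+\frac{\hbar\, t^\theta_{12}}{w+1}\right):\ V_1\otimes(V_2\otimes\sigma)\to(V_1\otimes V_2)\otimes\sigma.\tag{2.3}$$
Both associators are unitary and real-analytic in $h\in\mathbb R$.

Adding Casimir operators of single tensor factors to the residue at $0$ does not change the holonomy, since they commute with all the residues. So (2.3) is the associator of [DNTY2] with zero parameters, written for left modules.

### 2.3 Proof of Theorem D

We use the coproduct opposite to that of [DNTY2], so that $I$ is a left coideal. Let $i\mapsto\bar i$ be the involution of the Satake diagram, and let $w_\bullet$ be the longest element of the Weyl group of the black nodes. The algebra $I$ is generated by the $E_j,F_j$ for black $j$, the $\theta$-fixed Cartan elements, and
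$$F_i-c_iz_{\bar i}\,T_{w_\bullet}(E_{\bar i})\,k_i^{-1}\qquad(i\text{ white}).\tag{2.4}$$
Here $T_{w_\bullet}$ is Lusztig's automorphism, and the $z_i=\pm z_{\bar i}$ are constants determined by $\theta$. *Standard parameters* means that (2.4) has no additional Cartan term, and that $c_i=c_{\bar i}$ is the power of $q$ making $I$ stable under $*$.

**Step 1: formal equivalence.** We may treat each simple factor of $G_{\mathbb R}$ separately. By [DNTY2, Theorem 3], over $\mathbb C[[h]]$ the coideal is twist equivalent to the KZ model. Complex factors are covered as explained in the introduction there.

In the Hermitian case that theorem has one extra feature. A term $\eta\,\zeta_{V_2}/w$ must be added in (2.3), where $\zeta$ spans the centre of $\mathfrak k$ and $\eta\in\mathbb R[[h]]$ is uniquely determined. We show that $\eta=0$.

It suffices to find a Hopf automorphism preserving $I$ whose classical limit sends $\zeta$ to $-\zeta$. Transporting the equivalence by it replaces $\eta$ by $-\eta$, and uniqueness applies.

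By [KW], $\zeta=\zeta_{\mathfrak m}+\sum(e_\alpha+\theta e_\alpha)$. The sum is over the long positive restricted roots, which have multiplicity one, and each $e_\alpha$ is nonzero. The element $\zeta_{\mathfrak m}$ is central in $\mathfrak m=\operatorname{Lie}M$ and vanishes exactly in tube type.

* In tube type, one of these roots is a simple root $\alpha_o=-\theta\alpha_o$. Change the signs of $E_o$ and $F_o$.
* Otherwise, apply the diagram automorphism $i\mapsto\bar i$. Then multiply $E_i,F_i$ by the sign $z_i/z_{\bar i}$, for one $i$ in each white pair. This preserves $I$ because $c_i=c_{\bar i}$. It acts by $-1$ on the centre of $\mathfrak m$, because $\theta(H)=-w_\bullet\bar H$ on the Cartan subalgebra.

In both cases the classical limit preserves the line $\mathbb C\zeta$ and negates a nonzero component of $\zeta$. So it negates $\zeta$.

**Step 2: analytic families.** Let $h$ vary over $\mathbb R$. The modules $V_\lambda$ form real-analytic families of $*$-representations on fixed Hilbert spaces. We claim that $\dim\operatorname{Hom}_I(V_\lambda,\mathbf 1)=\dim V_\lambda^K$ for every $h$.

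This holds generically by Step 1, so semicontinuity gives $\ge$ everywhere. For $\le$ we use Letzter's argument [Le1]. By (2.4) and induction on weights, $V_\lambda=Iv_\lambda$ for a highest weight vector $v_\lambda$. So the dimension is at most one, and a nonzero invariant functional is nonzero on $v_\lambda$. This forces $\theta\lambda=-\lambda$.

If $\theta\alpha_i=-\alpha_i$, it also forces (2.4) to be singular on the $\alpha_i$-string through $v_\lambda$. There (2.4) is tridiagonal, with zero diagonal and nonzero adjacent entries. Hence $\langle\lambda,\alpha_i^\vee\rangle$ is even. These two conditions are the usual description of $\Lambda^+$ by the Satake diagram, which proves the claim.

By duality, all the spaces $\operatorname{Hom}_I(V,V')$ have constant dimension. They therefore form analytic bundles over $\mathbb R$.

Every projection $p\in\operatorname{End}_K(V)$ extends to an analytic family of projections $p_h\in\operatorname{End}_I(V)$. To see this, apply Rellich's theorem on analytic eigenprojections to a self-adjoint analytic section through $p$. The spaces $p'_h\operatorname{Hom}_I(V,V')p_h$ again have constant dimension. Thus the simple objects of $\mathcal M_q$ are labelled by $\operatorname{Irr}K$, and the fusion rules are classical.

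Choose analytic orthonormal bases of the multiplicity spaces $\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$ and $\operatorname{Hom}(\tau,V_\lambda\otimes\sigma)$. The associativity constraints of $(\mathcal C_q,\mathcal M_q)$ become a collection $\mathsf a(h)$ of unitary matrices, analytic in $h$. The KZ model gives a second such collection $\mathsf a'(h)$. By Step 1, their Taylor series at $0$ differ by a change of bases over $\mathbb C[[h]]$.

**Step 3: invariants.** Retain finitely many of these matrices. They involve finitely many multiplicity spaces. Let $\mathcal G$ be the product of the unitary groups of those spaces.

A real polynomial invariant of $\mathcal G$ has the form $f(\mathsf a,\mathsf a^*)$, where $f$ is a complex polynomial and $f(\mathsf a,\mathsf a^{-1})$ is invariant under $\mathcal G_{\mathbb C}$. Our matrices are unitary, so the values of the invariant on $\mathsf a(h)$ and $\mathsf a'(h)$ have the same Taylor series. They therefore agree for all real $h$.

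Polynomial invariants separate the orbits of a compact group. So, for our fixed $h$, any finitely many of the matrices can be matched by a unitary change of bases. By Tychonoff's theorem they can all be matched at once. This is the required unitary equivalence. ∎

From now on, a $G_q$-module is regarded as a module functor on $\mathcal M$.

## 3. Construction of the functors

### 3.1 The differential equation

Fix $s\in S$ and $X\in\mathcal H_s$. For $\sigma\in\operatorname{Rep}K$, let $\sigma^a$ be $\sigma$ with $m\in K_s$ acting as $a^{-1}ma$. This makes sense because $K_s=K\cap aKa^{-1}$. For $\kappa,\sigma\in\operatorname{Rep}K$ and $V\in\operatorname{Rep}G$, consider the finite-dimensional space
$$N=(\kappa\otimes V\otimes\sigma^a\otimes X)^{K_s}.$$
Give it an inner product coming from inner products on the factors that are invariant under the respective compact groups.

For an operator $T$, put
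$$\langle T\rangle_V(u)=\sum_{n\in\mathbb Z}\frac{s_V^nTs_V^{-n}}{u-2n}.$$
The sum is taken symmetrically and is evaluated by
$$\sum_n\frac{e^{2\pi inb}}{u-n}=\begin{cases}\pi e^{\pi i(2b-1)u}/\sin\pi u,&0<b<1,\\ \pi\cot\pi u,&b\in\mathbb Z.\end{cases}\tag{3.1}$$

Our equation is $\psi'=A(u)\psi$ on $N$, where
$$A(u)=A^{\kappa,V,\sigma,X}(u)=\langle R_0\rangle_V(u)+\langle R_1\rangle_V(u-1)+h\,t^{\mathfrak p_s}_{VX},\tag{3.2}$$
$$R_0=\hbar\,\Omega_{\kappa V},\qquad R_1=\hbar\,a_V\Omega_{\sigma V}a_V^{-1}.$$
It is natural in $\kappa,V,\sigma,X$. Its poles are at the integers, and the residues are skew-Hermitian.

Every $V$ is a summand of a representation of $G\rtimes\langle\theta\rangle$. For such representations, $\theta(a)=a^{-1}$ gives
$$A(u+2)=s_VA(u)s_V^{-1},\qquad A(-u)=-\theta_VA(u)\theta_V^{-1}.\tag{3.3}$$

**Lemma 2.** *As $\operatorname{Im}u\to+\infty$, $A(u)$ converges exponentially fast to*
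$$A_+=\tfrac h2\big(C^{\mathfrak g_s}_{V\otimes X}-C^{\mathfrak g_s}_X\big).$$
*This operator has real spectrum and commutes with $s_V$.*

*Proof.* By (3.1), $\langle T\rangle_V(u)\to-\frac{\pi i}2\operatorname{pr}(T)$ exponentially, where $\operatorname{pr}$ projects onto the commutant of $s_V$.

Write $D=\frac12\sum e_j\theta(e^j)$, using $\mathfrak a$-weight vectors with $\operatorname{Ad}(s)e_j=\omega_je_j$. Then $\operatorname{Ad}(a)$ multiplies the $j$-th term by $\omega_j$. In $\operatorname{pr}(D+aDa^{-1})$, the terms with $\omega_j\ne\pm1$ are projected away and those with $\omega_j=-1$ cancel. What remains is $C^{\mathfrak k_s}-C^{\mathfrak p_s}$. So the limit of $A(u)$ is
$$-\tfrac h2\big(2t^{\mathfrak k_s}_{\kappa V}+2t^{\mathfrak k_s}_{\sigma^aV}+C_V^{\mathfrak k_s}-C_V^{\mathfrak p_s}\big)+h\,t^{\mathfrak p_s}_{VX}.$$
On $K_s$-invariants, $t^{\mathfrak k_s}_{\kappa V}+t^{\mathfrak k_s}_{\sigma^aV}=-t^{\mathfrak k_s}_{VX}-C^{\mathfrak k_s}_V$. This gives $A_+$.

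By Kostant's theorem on tensor products, $V\otimes X\in\mathcal H_s$. So the two commuting Casimir operators have real spectrum. They commute with $s_V$ because $s$ centralizes $\mathfrak g_s$. ∎

Since $A_+$ has real spectrum, $e^{\pm uA_+}$ grows only polynomially in vertical strips. Successive approximation therefore gives a unique solution $\psi_\infty$ on the upper half-plane such that $\psi_\infty(u)e^{-uA_+}\to1$ exponentially in vertical strips. By uniqueness,
$$\psi_\infty(u+2)=s_V\,\psi_\infty(u)\,s_V^{-1}e^{2A_+}.\tag{3.4}$$

### 3.2 Two variables

On $(\kappa\otimes V_1\otimes V_2\otimes\sigma^a\otimes X)^{K_s}$ define, for $\{j,k\}=\{1,2\}$,
$$A_j(u_1,u_2)=A^{(j)}(u_j)+\hbar\langle t_{12}\rangle_{V_j}(u_j-u_k)+\hbar\langle t_{12}^\theta\rangle_{V_j}(u_j+u_k).$$
Here $A^{(j)}$ is the expression (3.2) for $V_j$.

**Lemma 3.** *The system $\partial_j\psi=A_j\psi$ is flat, and*
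$$\begin{aligned}
A_2(0,u)&=A^{\kappa\otimes V_1,V_2,\sigma,X}(u),&&\text{(a)}\\
A_2(1,u)&=a_{V_1}A^{\kappa,V_2,V_1\otimes\sigma,X}(u)\,a_{V_1}^{-1},&&\text{(b)}\\
(A_1+A_2)(u,u)&=A^{\kappa,V_1\otimes V_2,\sigma,X}(u),&&\text{(c)}\\
A_2(+i\infty,u)&=A^{\kappa,V_2,\sigma,V_1\otimes X}(u).&&\text{(d)}
\end{aligned}$$
*The same identities hold with the indices exchanged.*

*Proof.* Conjugating $t^\theta$ by $s_{V_1}$, by $s_{V_2}$, or by $a_{V_1}a_{V_2}$ gives the same result, and $t$ is $G$-invariant. Hence
$$\langle t\rangle_{V_1}(u)=-\langle t\rangle_{V_2}(-u),\qquad\langle t^\theta\rangle_{V_1}=\langle t^\theta\rangle_{V_2}.$$
In particular $\partial_1A_2=\partial_2A_1$.

With these remarks, (a) and (b) follow from $t+t^\theta=2t^{\mathfrak k}$, and (c) follows from $D_{V_1\otimes V_2}=D_{V_1}+D_{V_2}+t^\theta_{12}$. In (d), the two interaction terms tend to $\frac h2\operatorname{pr}(t)-\frac h2\operatorname{pr}(t^\theta)=h\,t_{12}^{\mathfrak p_s}$.

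It remains to prove $[A_1,A_2]=0$. We may assume that $\theta$ acts on $V_1$. Fix a nonreal $u_2$ and regard the commutator as a function of $u_1$. Under $u_1\mapsto u_1+2$ it is conjugated by the unitary $s_{V_1}$. Under $u_1\mapsto-u_1$ it is conjugated by $\theta_{V_1}$ and changes sign.

Up to these symmetries, its only possible poles are simple poles at $0$, $1$ and $u_2$. At the first two, the residue vanishes by (a), (b) and naturality, since $\Omega_{\kappa V_1}$ and $\Omega_{\sigma V_1}$ are $K$-endomorphisms. At $u_2$, write the commutator as $[A_1,A_1+A_2]$. Its residue vanishes by (c), since $t_{12}$ is a $G$-endomorphism. So the commutator is entire.

As in Lemma 2, $A_1(+i\infty,u_2)=\frac h2(C^{\mathfrak g_s}_{V_1\otimes X}-C^{\mathfrak g_s}_X)$. This is an endomorphism of the module $V_1\otimes X$, so it commutes with (d). The commutator thus tends to $0$ at $+i\infty$, and by symmetry at $-i\infty$. It vanishes by Liouville's theorem. ∎

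### 3.3 The module functor

Put $F(\sigma)=\operatorname{Ind}_{K_s}^K(\sigma^a\otimes X)$, using algebraic induction. Frobenius reciprocity gives
$$(\kappa\otimes V\otimes F\sigma)^K=N,\qquad(\kappa\otimes F(V\otimes\sigma))^K=a_V^{-1}N.$$
The maps $a_V^{-1}\operatorname{Hol}(A)$ are natural in $\kappa$. They therefore define isomorphisms
$$c_{V,\sigma}:V\otimes F\sigma\to F(V\otimes\sigma).$$
These are natural in $V,\sigma,X$, and $c_{\mathbf 1,\sigma}=1$.

**Proposition 4.** *$(F,c)$ is a module functor.*

*Proof.* We use Drinfeld's method of asymptotic zones [Dr]. Take the triangle $0<u_1<u_2<1$, put $v_j=1-u_j$, and blow up $(0,0)$ and $(1,1)$. This gives a pentagon. Along its boundary the flat system has logarithmic poles with normal crossings and skew-Hermitian residues.

At a corner with coordinates $y_1,y_2$ and residues $Q_1,Q_2$, there is a unique solution $H(y)y_1^{Q_1}y_2^{Q_2}$ with $H$ holomorphic and $H(0)=1$. We use the following coordinates.

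| Corner | Coordinates | Object |
|---|---|---|
| 1 | $u_1/u_2,\ u_2$ | $V_1\otimes(V_2\otimes F\sigma)$ |
| 2 | $1-u_1/u_2,\ u_2$ | $(V_1\otimes V_2)\otimes F\sigma$ |
| 3 | $1-v_2/v_1,\ v_1$ | $F((V_1\otimes V_2)\otimes\sigma)$ |
| 4 | $v_2/v_1,\ v_1$ | $F(V_1\otimes(V_2\otimes\sigma))$ |
| 5 | $u_1,\ v_2$ | $V_1\otimes F(V_2\otimes\sigma)$ |

The solutions at adjacent corners differ by the holonomy of the equation induced on the edge between them. The normal coordinates $u_2,\ u_2-u_1,\ v_1,\ v_2,\ u_1$ of the five edges are monomials in the corner coordinates, so no correction factors occur.

By Lemma 3(a), (b), (c), the edges $1\to5$, $5\to4$ and $2\to3$ give $1\otimes c_{V_2,\sigma}$, $c_{V_1,V_2\otimes\sigma}$ and $c_{V_1\otimes V_2,\sigma}$. Here the factors $a_{V_j}^{-1}$ are inserted as in the definition of $c$.

On the edge $4\to3$, with $w=v_2/v_1$, the equation is (2.3) conjugated by $a_{V_1}a_{V_2}$. It gives $F(\Psi)$.

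On the edge $1\to2$, with $w=u_1/u_2$, the equation is (2.3) with residue $\hbar\,\Omega_{\kappa V_1}$ at $0$. On $(\kappa\otimes V_1\otimes V_2\otimes F\sigma)^K$ we have $C^{\mathfrak k}_{\kappa\otimes V_1}=C^{\mathfrak k}_{V_2\otimes F\sigma}$. So $\Omega_{\kappa V_1}$ and $\Omega_{F\sigma,V_2}$ differ by Casimir operators of single factors, and this edge gives $\Psi_{V_1,V_2,F\sigma}$.

The pentagon is simply connected. Therefore
$$F(\Psi)\circ c_{V_1,V_2\otimes\sigma}\circ(1\otimes c_{V_2,\sigma})=c_{V_1\otimes V_2,\sigma}\circ\Psi_{V_1,V_2,F\sigma},$$
which is the module functor axiom. ∎

Define $\Phi_s(X)=(F,c)$. The functor $\Phi_s$ is exact and faithful. Its underlying $K$-module is $\operatorname{Ind}_{K_s}^KX$, which proves Theorem A(2).

### 3.4 Tensoring with finite-dimensional modules

For $Y\in\mathcal C$ and a module functor $F$, let $Y\otimes F$ be the functor $\sigma\mapsto Y\otimes F\sigma$, with structure maps $(1_Y\otimes c)\,\Psi^{-1}(\beta\otimes1)\Psi$. Since $\mathcal C$ is braided, this is an action of $\mathcal C$ on $G_q$-modules. In particular $Y\otimes-$ is exact, with adjoint $Y^*\otimes-$.

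**Proposition 5.** $\Phi_s(Y\otimes X)\cong Y\otimes\Phi_s(X)$.

*Proof.* For the equation $A^{\kappa,Y,\sigma,X}$, put $J=\psi_0^{-1}\psi_\infty$, using the principal branch in the upper half-plane. By naturality, $J$ defines an isomorphism of the underlying functors. We check that it respects the structure maps.

Use the two-variable system with $V_1=Y$ at a point $z$ of the upper half-plane and $V_2=V$ at $u\in(0,1)$. Let $T(z)$ be the holonomy in $u$. For $j=0,1$, put $A^{[j]}(z)=A_1(z,j)$. This commutes with the residue of $A_2$ at $u=j$. Flatness and (2.2) give
$$T'=A^{[1]}T-TA^{[0]}.$$
Let $\psi_0^{[j]},\psi_\infty^{[j]},J^{[j]}$ be the objects attached to the equation $A^{[j]}$. Then
$$T_0=(\psi_0^{[1]})^{-1}T\psi_0^{[0]},\qquad T_\infty=(\psi_\infty^{[1]})^{-1}T\psi_\infty^{[0]}$$
are independent of $z$, and
$$T_0J^{[0]}=J^{[1]}T_\infty.\tag{3.5}$$
By Lemma 3(a), (b), we have $J^{[0]}=1_V\otimes J_\sigma$ and $J^{[1]}=a_VJ_{V\otimes\sigma}a_V^{-1}$.

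By Lemma 3(d) and variation of constants, $T(z)$ converges exponentially to $\operatorname{Hol}(A^{\kappa,V,\sigma,Y\otimes X})$ as $z\to i\infty$. This limit commutes with the common limit of $A^{[0]}$ and $A^{[1]}$, so it equals $T_\infty$. Thus $a_V^{-1}T_\infty$ is the structure map of $\Phi_s(Y\otimes X)$.

The matrix $T_0$ compares the corner solution at $u\ll z\ll1$ with the corner solution at $z\ll1,\ 1-u\ll1$. We can pass between them in four steps.

1. Follow the edge $1\to2$ of the triangle $u<z$. This gives $\Psi$.
2. Move $z$ above $u$, so that $z-u$ turns through the angle $\pi$. This gives $e^{\pi i\hbar t}$, that is, $\beta$.
3. Follow the edge $2\to1$ of the triangle $z<u$. This gives $\Psi^{-1}$.
4. Follow the edge $1\to5$ of that triangle. This gives $a_V(1_Y\otimes c)$.

So $a_V^{-1}T_0$ is the structure map of $Y\otimes\Phi_s(X)$, and (3.5) is the required compatibility. ∎

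## 4. Submodules

A submodule of $\Phi(X)$ gives a sub-local system of (3.2). We show that its degree is both real and purely imaginary, which forces it to be constant.

**Proposition 6.** *Let $s_1,\dots,s_n\in S$ be distinct and let $X_i\in\mathcal H_{s_i}$. Every submodule of $\bigoplus\Phi_{s_i}(X_i)$ has the form $\bigoplus\Phi_{s_i}(X_i')$ for submodules $X_i'\subset X_i$.*

*Proof.* Let $F'$ be a module subfunctor of $F=\bigoplus\Phi_{s_i}(X_i)$. Put $E=F(\mathbf 1)$ and $E'=F'(\mathbf 1)$. Take $\sigma=\mathbf 1$, and let $V$ be a representation of $G\rtimes\langle\theta\rangle$. Consider the direct sum of the equations (3.2) on $N=(\kappa\otimes V\otimes E)^K$. The operators $s_V,a_V$ act on the $i$-th summand through $s_i,a_i$. Put
$$N_0=(\kappa\otimes V\otimes E')^K,\qquad N_1=a_V(\kappa\otimes F'(V))^K.$$
Then $\operatorname{Hol}(A)N_0=N_1$. By functoriality, $N_0$ is stable under $R_0$ and $\theta_V$. Likewise $N_1$ is stable under $R_1$ and $a_V\theta_Va_V^{-1}=s_V\theta_V$.

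*A holomorphic family of subspaces.* For $0<u<1$, put
$$L(u)=\psi_0(u)N_0=H_0(u)N_0=H_1(u)N_1.$$
The function $H_j$ is holomorphic and invertible for $|\operatorname{Re}u-j|<1$. By (3.3) and uniqueness of $H_j$, we have $L(-u)=\theta_VL(u)$ and $L(2-u)=s_V\theta_VL(u)$ on these two strips. So $L$ extends to a holomorphic map from $\mathbb C$ to a Grassmannian, with $L(u+2)=s_VL(u)$. Away from the integers it is spanned locally by solutions.

*Its limit at infinity.* On the upper half-plane, write $L(u)=\psi_\infty(u)N_\infty$. By (3.4), $N_\infty$ is stable under $s_V^{-1}e^{2A_+}$. The operator $s_V$ is unitary, $A_+$ has real spectrum, and they commute. So both are polynomials in $s_V^{-1}e^{2A_+}$. Hence $N_\infty$ is stable under $A_+$, and $L(u)\to N_\infty$ as $u\to+i\infty$.

*Its degree.* Let $\Pi(u)$ be the orthogonal projection onto $L(u)$, and put $g(u)=\operatorname{tr}(\Pi(u)A(u))$. If $\omega$ is the wedge product of a local basis of solutions spanning $L$, then $g=\partial_u\log\|\omega\|^2$. Therefore
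$$\partial_{\bar u}g=\frac{\|\omega\|^2\|\omega'\|^2-|\langle\omega,\omega'\rangle|^2}{\|\omega\|^4}\ge0.$$
The function $g$ is odd and $2$-periodic. At $+i\infty$ it tends to the real number $g_+=\operatorname{tr}(A_+|_{N_\infty})$. Near $j=0,1$ it equals $\operatorname{tr}(R_j|_{N_j})/(u-j)+O(1)$. Stokes' theorem on a period strip, punctured at $0$ and $1$, gives
$$\iint\partial_{\bar u}g=2ig_+-\pi\operatorname{tr}(R_0|_{N_0})-\pi\operatorname{tr}(R_1|_{N_1}).$$
The left side is nonnegative and the right side is purely imaginary, so both vanish. Thus $\omega'$ is proportional to $\omega$, and $L$ is constant. In particular, $N_0$ is stable under $s_V$ and $A_+$.

*Conclusion.* By (C1), $E$ is the module of sections of an equivariant sheaf on the closed subvariety $\bigsqcup_iK\cdot s_i\subset G$. The operator $s_V$ is induced by multiplication on $V\otimes E$ by the matrix-valued function $G\to\operatorname{End}V$. Since $\kappa$ and $V$ are arbitrary, $E'$ is stable under $\mathbb C[G]$.

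The imprimitivity theorem ([PS], [GE1, §2.2]) says that taking the fibre is an equivalence from equivariant sheaves on $K/K_{s_i}$ to representations of $K_{s_i}$. Hence $E'=\bigoplus\operatorname{Ind}_{K_{s_i}}^KX_i'$ for $K_{s_i}$-submodules $X_i'\subset X_i$.

Every $K_{s_i}$-type occurs in some $\kappa$. So stability under $A_+$ says that $t^{\mathfrak g_{s_i}}_{VX_i}$ preserves $V\otimes X_i'$. Taking $V$ faithful shows that $X_i'$ is stable under $\mathfrak g_{s_i}$. ∎

**Corollary 7.** *The functor $\Phi$ takes values in $\mathcal H_q$, is fully faithful, and preserves simplicity. Its essential image is closed under subquotients.*

*Proof.* Only fullness is not immediate. The graph of a morphism $\Phi X\to\Phi X'$ is $\Phi(\Gamma)$ for some $\Gamma\subset X\oplus X'$. Since $\Phi$ is exact and faithful, $\Gamma\to X$ is an isomorphism. So $\Gamma$ is the graph of a morphism. ∎

## 5. The spherical algebra

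Let $Z=B^I$. The algebra $B$ is itself a $G_q$-module, with $\operatorname{Hom}(B,E)=E^I$. Its endomorphisms are the right multiplications by elements of $Z$.

As a $U_q$-module, $B=\bigoplus_{\lambda\in\Lambda^+}V_\lambda$. So $Z$ has a basis $b_\lambda=b_{\ell,v}$, where $v\in V_\lambda$ and $\ell$ are invariant. Filter $B$ by $|\lambda|\le n$. This is an algebra filtration, and $\dim Z_{\le n}\sim c\,n^r$ for some $c>0$. Recall also that $\mathcal O_q$, and hence $B$, is a domain [Jo].

Choose the positive system
$$\Sigma_s^+=\{\alpha\in\Sigma^+:\alpha(x)=0\}\cup\{-\alpha:\alpha(x)=1\},$$
with half-sum $\rho_s$, counted with multiplicities. For $\nu\in\mathfrak a_0$, let $X_{s,\nu}\in\mathcal H_s$ be the spherical principal series of $G_{s,\mathbb R}$. Evaluation at the identity is an $M$-invariant functional $\mathrm{ev}$ on it. It satisfies $\mathrm{ev}\circ\mathfrak g_\alpha=0$ for $\alpha\in\Sigma_s^+$, and $\mathrm{ev}\circ H=(\nu+\rho_s)(H)\,\mathrm{ev}$ for $H\in\mathfrak a$.

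The next result is a form of Letzter's restriction theorem [Le2] that also identifies the characters of our modules.

**Proposition 8.** *There is an algebra isomorphism $\gamma:Z\to\mathbb C[\mathbb T]^W$ such that $b\in Z$ acts on the invariant line of $\Phi_s(X_{s,\nu})$ by $\gamma(b)(\pi ix-h\nu)$.*

*Proof.* **One formula for all $s$.** Take $\kappa=\sigma=\mathbf 1$ and $V=V_\lambda$. Then $\mathrm{ev}$ identifies $N$ with $V^M$.

Choose orthonormal bases $e_{\alpha,j}$ of the real root spaces with $e_{-\alpha,j}=-\theta e_{\alpha,j}=e_{\alpha,j}^*$. Then
$$D=D_0+\sum_{\alpha\in\Sigma}D_\alpha,\qquad D_\alpha=-\tfrac12\sum_je_{\alpha,j}^2,$$
where $D_0$ is Hermitian of $\mathfrak a$-weight zero and $D_\alpha^*=D_{-\alpha}$.

We have $t^{\mathfrak p_s}=t^{\mathfrak a}+\frac12\sum(e+e^*)\otimes(e+e^*)$, summed over $e=e_{\alpha,j}$ with $\alpha\in\Sigma_s^+$. Since $\mathrm{ev}\circ e=0$, we may replace $(e+e^*)_X$ by $-(e-e^*)_X$. On invariants the latter equals $(e-e^*)_V$. Using $\frac12\sum[e,e^*]=\rho_s$, we find that $t^{\mathfrak p_s}_{VX}$ acts on $V^M$ by
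$$\nu+\rho_s+\tfrac12\sum(e+e^*)(e-e^*)=\nu-\sum_{\alpha\in\Sigma_s^+}(D_\alpha-D_{-\alpha}).\tag{5.1}$$

The rest of $A(u)$ is $\hbar\sum_na^nDa^{-n}/(u-n)$. From (3.1) and (5.1) we obtain
$$A(u)=e^{\pi ixu}\big(A^\circ(u)+h\nu\big)e^{-\pi ixu},$$
$$A^\circ(u)=\frac{\pi\hbar}{\sin\pi u}\Big(D_0\cos\pi u+\sum_{\alpha\in\Sigma^+}\big(e^{-\pi iu}D_\alpha+e^{\pi iu}D_{-\alpha}\big)\Big).$$
For roots with $\alpha(x)\in\{0,1\}$, this uses the identity $\pi\hbar\cot\pi u\pm h=\pi\hbar\,e^{\pm\pi iu}/\sin\pi u$.

Substitute $\psi=e^{\pi ixu}\tilde\psi$. By (2.1), $b_\lambda$ acts by the value at $\xi=\pi ix-h\nu$ of
$$\gamma(b_\lambda)(\xi):=\ell\big(\operatorname{Hol}(A^\circ-\xi)\,v\big),\qquad\xi\in\mathfrak a.$$
This is an entire function that does not depend on $s$. The linear map $\gamma$ is multiplicative on $\pi i\mathcal A+\mathfrak a_0$, which has nonempty interior. So it is multiplicative everywhere.

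**Invariance and degree.** For $w\in W_s$, the modules $X_{s,\nu}$ and $X_{s,w\nu}$ have the same spherical composition factor. Since $\Phi_s$ is exact,
$$\gamma(b)(\pi ix-h\nu)=\gamma(b)(\pi ix-hw\nu).$$
Take $x$ on each wall of $\mathcal A$ and continue analytically in $\nu$. This shows that $\gamma(b)$ is invariant under a generating set of $W\ltimes\pi iQ^\vee$. It is therefore a $W$-invariant holomorphic function on $\mathbb T$.

For real $u$, the operator $A^\circ(u)$ is skew-Hermitian. So (2.2) gives
$$|\gamma(b_\lambda)(\xi)|\le\|\ell\|\,\|v\|\,e^{|\lambda|\,|\operatorname{Re}\xi|}.$$
By Cauchy's estimates, $\gamma(b_\lambda)$ involves only characters $\mu$ with $|\mu|\le|\lambda|$. Thus $\gamma$ maps $Z_{\le n}$ into $\mathbb C[\mathbb T]^W_{\le n}$. These spaces have the same dimension by (C2), so it remains to prove injectivity.

**Injectivity.** For $x$ in the interior of $\mathcal A$, the module $X_{s,\nu}$ is one-dimensional. By Corollary 7, the corresponding modules $\Phi_s(X_{s,\nu})$ are simple and pairwise nonisomorphic.

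For a character $\chi$ of $Z$, the module $B/B\ker\chi$ is generated by its invariant line, so it has a unique simple quotient. The modules above therefore have distinct characters. Hence $\gamma(Z)$ separates the points of an open subset of $\mathbb T$, and so contains $r$ algebraically independent functions. Consequently $\dim\gamma(Z_{\le n})\ge c'n^r$ for some $c'>0$.

If $\ker\gamma$ contained a nonzero element of $Z_{\le m}$, then, since $Z$ is a domain,
$$\dim\gamma(Z_{\le n})\le\dim Z_{\le n}-\dim Z_{\le n-m}=o(n^r).$$
This is a contradiction. ∎

**Lemma 9.** *For $\tau\in\mathcal M$, the $Z$-module $B_\tau=\operatorname{Hom}_{\mathcal M}(\tau,B)$ is torsion-free of rank at most $\dim\tau^M$.*

*Proof.* It is torsion-free because $B$ is a domain. By (C2), $\dim\operatorname{Hom}_K(\tau,V_\lambda)\le\dim\tau^M$ for $\lambda\in\Lambda^+$. So $d$ independent elements of degree at most $m$ give
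$$d\cdot\dim Z_{\le n-m}\le\dim\tau^M\cdot\dim Z_{\le n}.$$
Let $n\to\infty$. ∎

## 6. Every Harish-Chandra module arises

**Proposition 10.** *For every maximal ideal $\mathfrak j\subset Z$ and every $n\geq1$, the module $B/B\mathfrak j^n$ lies in the essential image of $\Phi$.*

*Proof.* By Proposition 8 and (C1), $\mathfrak j$ is the ideal of a point $\pi ix-h\nu$ with $x\in\mathcal A$ and $\nu\in\mathfrak a_0$. Let $P$ be as in (C3), and put $Z'=\operatorname{End}(P)$. Let $\mathfrak j'\subset Z'$ be the maximal ideal determined by the spherical vector of $X_{s,\nu}$. Then $P_n=P/\mathfrak j'^nP$ belongs to $\mathcal H_s$.

The invariants of $\Phi_s(P_n)$ are $Z'/\mathfrak j'^n$. The algebra $Z$ acts on them, commuting with $Z'$. So it acts through homomorphisms $Z\to Z'/\mathfrak j'^n$, compatible in $n$. These send $\mathfrak j$ into $\mathfrak j'$, by Proposition 8 applied through the map $P_1\to X_{s,\nu}$.

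The vector $1$ generates $P_n$. By Proposition 6 it also generates $\Phi_s(P_n)$. So the maps $B\to\Phi_s(P_n)$ are surjective, and so are the maps $Z\to Z'/\mathfrak j'^n$ on invariants. The induced map of completions $\hat Z\to\hat Z'$ is a surjection between regular local rings of dimension $r$. It is therefore an isomorphism.

For each $\tau$ we now have a map
$$B_\tau\otimes_Z\hat Z\to\operatorname{Hom}_{K_s}(\tau,P)\otimes_{Z'}\hat Z'.$$
The target is free of rank $\dim\tau^M$ by (C3), and the map is surjective by Nakayama's lemma. The source is torsion-free of rank at most $\dim\tau^M$, by Lemma 9 and flatness of $\hat Z$. So the map is an isomorphism. Reducing modulo $\mathfrak j^n$ gives $B/B\mathfrak j^n\cong\Phi_s(P_n)$. ∎

**Proof of Theorem A(1).** For $Y\in\mathcal C$, adjunction gives
$$\operatorname{Hom}(Y\otimes B,E)=\operatorname{Hom}(B,Y^*\otimes E)=\operatorname{Hom}_{\mathcal M}(Y,E).\tag{6.1}$$
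So the modules $Y\otimes B$ are projective, and every $E\in\mathcal H_q$ is a quotient of one of them.

For $E\in\mathcal H_q$, the space (6.1) is a finite-dimensional $Z$-module. It is annihilated by a product $\prod\mathfrak j_i^{n_i}$ of powers of distinct maximal ideals. Hence $E$ is a quotient of $\bigoplus_iY\otimes(B/B\mathfrak j_i^{n_i})$.

This module lies in the essential image by Propositions 10 and 5. By Corollary 7, so does $E$, and $\Phi$ is an equivalence. ∎

**Proof of admissibility.** We use Godement's method of polynomial identities. By (6.1) and duality,
$$\mathcal R=\operatorname{End}(Y\otimes B)\cong B_{Y^*\otimes Y}$$
as $Z$-modules, where $Z$ acts by postcomposition. By Lemma 9 this module is torsion-free of finite rank. Precomposition embeds $\mathcal R^{\mathrm{op}}$ in a matrix algebra over the fraction field of $Z$. So $\mathcal R$ satisfies a standard polynomial identity.

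By Kaplansky's theorem, a primitive quotient of $\mathcal R$ is finite-dimensional over its centre. That centre is a field of countable dimension over $\mathbb C$, hence equals $\mathbb C$. So simple $\mathcal R$-modules are finite-dimensional.

If $E$ is simple, projectivity shows that (6.1) is zero or a simple $\mathcal R$-module. Thus $E$ is admissible. ∎

## 7. Unitarity and the corollaries

### 7.1 Proof of Theorem A(3)

Let $X^\dagger\in\mathcal H_s$ be the Hermitian dual of $X$. Pair $\Phi_s(X)(\sigma)$ with $\Phi_s(X^\dagger)(\sigma)$ by integration over $U\cap K$. On the spaces $N$, this is the tensor product of the given pairings.

For real $u$, the first two terms of (3.2) are skew-Hermitian operators on $\kappa\otimes V\otimes\sigma$. An element of $\mathfrak p_s\cap\mathfrak g_{\mathbb R}$ is Hermitian on $V$ and skew for the pairing of $X$ with $X^\dagger$. So the operator $A(u)$ for $X^\dagger$ is minus the adjoint of the operator $A(u)$ for $X$.

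The holonomies therefore preserve the pairing, and so does the unitary $a_V$. By (H), $\Phi_s(X^\dagger)$ is the Hermitian dual of $\Phi_s(X)$.

An invariant sesquilinear form is the same as a morphism to the Hermitian dual. By full faithfulness, the invariant forms on $\Phi_s(X)$ are exactly those obtained by integrating invariant forms on $X$. Every $K_s$-type occurs in a $K$-type. So the integrated form is positive definite if and only if the form on $X$ is. ∎

### 7.2 Proof of Corollary B

By [GE1, §4], the irreducible covariant representations of $(K,G/K)$ correspond to pairs $(p,\delta)$. Here $p$ runs through representatives of $\mathbb T/W$, and $\delta$ is an irreducible representation of the stabilizer of $p$ in $K$.

By (C1), we can take as representatives the points $p=e^{\pi ix-h\nu}K$, with $x\in\mathcal A$ and $\nu\in\mathfrak a_0$ dominant for $\Sigma_s^+$. The stabilizer of $p$ is the centralizer of $se^{-2h\nu}$ in $K$. By uniqueness of elliptic and hyperbolic parts, this is the centralizer of $\nu$ in $K_s$. It is thus the complexified maximal compact subgroup of the Levi subgroup $L_\nu\subset G_{s,\mathbb R}$ centralizing $\nu$.

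By Vogan's theorem [Vo], taking the lowest type is a bijection from the irreducible tempered representations of $L_\nu$ with real infinitesimal character onto the irreducible representations of its maximal compact subgroup. Let $T_\delta$ correspond to $\delta$.

By the Langlands classification, the simple objects of $\mathcal H_s$ are the Langlands quotients $J_s(T_\delta,\nu)$, each occurring once. This parametrization is Afgoustidis's classical Mackey bijection [Af], restricted to real parameters. By Theorem A,
$$(p,\delta)\longmapsto\Phi_s\big(J_s(T_\delta,\nu)\big)$$
is a bijection onto the isomorphism classes of simple $G_q$-modules. ∎

When $p$ lies in the compact symmetric space, that is, when $\nu=0$, the resulting module is unitarizable by Theorem A(3).

### 7.3 Proof of Corollary C

Let $e\in\mathcal D$ be a minimal projection in the matrix block of a simple object $\tau\in\mathcal M_q$. The module $\mathcal De$ represents $\operatorname{Hom}_{\mathcal M}(\tau,-)$, so by (6.1) it is a summand of some $Y\otimes B$. Hence $e\mathcal De$ satisfies a standard polynomial identity.

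In an irreducible representation on a Hilbert space $\mathsf H$, the algebra $e\mathcal De$ is strongly dense in the bounded operators on $e\mathsf H$. The identity is multilinear, so it passes to the strong closure. Therefore $\dim e\mathsf H<\infty$. It follows that $\mathcal D$ acts by finite rank operators, and $C^*(G_q)$ is liminal.

It also follows that $\mathcal D\mathsf H$ is a simple unitary $G_q$-module. Conversely, $\mathcal D$ acts boundedly on every unitary module [DC, §3], so a simple unitary module completes to an irreducible representation. Theorem A now gives the description of the spectrum.

For property (T), we first identify the trivial representation. Take $s=1$, $X=\mathbb C$ and $\kappa=\sigma=\mathbf 1$. Then $A(u)$ is a scalar multiple of $\cot\pi u$ on $V_\lambda^K$, and its holonomy is $1$. So $\Phi_1(\mathbb C)$ is the trivial representation. Its parameter is $(x,\nu)=(0,\rho)$, where $\rho=\rho_1$.

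The representations with a nonzero invariant vector form an open subset of the spectrum. This subset is homeomorphic to the spectrum of the corresponding corner of $C^*(G_q)$, which is a completion of $Z$. By Proposition 8 and Theorem A(3), it is the subspace of $\mathbb T/W$ consisting of the points $\pi ix-h\nu$ for which the spherical constituent of $X_{s,\nu}$ is unitarizable.

At such a point $|\nu|\le|\rho_s|$, by the Helgason–Johnson theorem on bounded spherical functions [He]. For small $x\ne0$, the group $G_{s,\mathbb R}$ is one of finitely many proper Levi subgroups, and $|\rho_s|<|\rho|$. So all unitary points near $(0,\rho)$ have $x=0$.

The trivial representation of $G_q$ is therefore isolated exactly when that of $G_{\mathbb R}$ is isolated among spherical unitary representations with real parameter. This holds if $G_{\mathbb R}$ has property (T). Otherwise $G_{\mathbb R}$ has a factor locally isomorphic to $SO(n,1)$ or $SU(n,1)$, whose real complementary series approaches the trivial representation [Ko]. ∎
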